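# The infinite gap method and the statistics of 2+1 dimensional anomalous waves for the focusing Davey–Stewartson 2 equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The focusing Davey–Stewartson 2 (DS2) equation is an integrable model for anomalous (rogue) waves (AWs) in 2+1 dimensions. Its doubly periodic Cauchy problem has been solved to leading order near the unstable background, and special breathers are known to blow up. We determine the long-time statistics of large waves in the exact solution, for generic smooth data of any size on any torus. The fraction of space-time where the amplitude exceeds $A$ is $(\kappa+o(1))A^{-4}$, and waves higher than $A$ occur with frequency $(\nu+o(1))/A$. When $\nu>0$, almost all of these waves have the same rational profile. The constants are integrals over a codimension four subset of an infinite-dimensional isospectral torus. They are positive for generic small perturbations of the background whenever two nondegenerate unstable modes satisfy an elementary triangle inequality.

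## 1. Introduction

An anomalous wave is a rare event, so a theory of AWs should say how rare it is. In 1+1 dimensions much is known. For the periodic focusing Nonlinear Schrödinger (NLS) equation, the finite gap method describes the recurrence of AWs [3], and the conservation laws keep every smooth solution bounded. Simulations of modulation instability lead to the Rayleigh law [4]. Large deviation principles for random data have been proposed [5], and proved in weakly nonlinear regimes [6, 7].

Grinevich and Santini [1] pointed out that neither the deterministic nor the statistical theory is understood in 2+1 dimensions, and proposed the focusing DS2 equation as the model on which to build them. They solved its doubly periodic Cauchy problem to leading order near the background, and left blow-up for later work. Explicit DS2 solutions can indeed blow up [8, 9]. Coppini, Grinevich and Santini [2] then found that the breather with two perpendicular modes blows up for special values of a parameter and is arbitrarily high for nearby values. Their matched asymptotics indicate that blow-up is not generic. This leaves open how often a solution of the Cauchy problem produces a wave of a given large height.

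In this paper we answer that question for the exact equation, with no smallness assumption. For generic smooth data, as $A\to\infty$:

i) the amplitude exceeds $A$ on a fraction $(\kappa+o(1))A^{-4}$ of space-time;

ii) the number of waves higher than $A$, per unit area and time, is $(\nu+o(1))/A$;

iii) if $\nu>0$, almost every such wave is a lump [10] which contracts and expands again.

The exponents and the profile are independent of the data and of the torus. The constants $\kappa,\nu$ are finite, and they are positive under an explicit condition on the unstable modes. In that case the long-time fourth moment of $u$ is infinite, in sharp contrast with NLS. The precise statements are in Section 9.

The mechanism is as follows. The DS2 flow is linear on a torus of phases, whose singular points form a set of real codimension four. Near most of this set $u=2\mu/(|\zeta|^2+|\mu|^2)$, where $\zeta,\mu$ are complex transversal coordinates. A typical three-dimensional space-time orbit misses the singular set, but passes within distance $1/A$ of it with frequency of order $1/A$. The main difficulties are to prove that the frequencies of the flow are generically independent, and that degenerate singular points do not affect the tail. For both we use the infinitely many small handles of the spectral curve.

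Several ingredients are due to others. The perturbative picture of the spectral curve goes back to Krichever [11]; for the Dirac operator see Taimanov [12] and Bohle, Pedit and Pinkall [13]. Compactifications of finite genus isospectral sets by singular potentials appear in Schmidt [14]. The first derivative computed in Section 6 is an analogue of the Petri map [15]. The idea that singularities determine power-law tails is familiar from Berry's work on caustics [16].

## 2. Preliminaries

Let $T^2=\mathbb C/\Gamma$ be any flat torus, $z=x+iy$ and $\partial=\partial_z$. We write $\langle\cdot\rangle$ for the mean over $T^2$. The Cauchy problem is

$$iu_t+u_{xx}-u_{yy}+2qu=0,\qquad q_{xx}+q_{yy}=(|u|^2)_{xx}-(|u|^2)_{yy},\qquad \langle q\rangle=0, \tag{1}$$

with $u(\cdot,0)=u_0\in C^\infty(T^2)$. It is locally well posed in $H^s$, $s>1$, and smoothness persists. The auxiliary linear problem is

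$$\bar\partial\psi_1+U\psi_2=0,\qquad \partial\psi_2-\bar U\psi_1=0,\qquad U=u/2. \tag{2}$$

It is invariant under $J(v_1,v_2)=(-\bar v_2,\bar v_1)$. We identify the quaternions $\mathbb H$ with the matrices $\begin{pmatrix}\alpha&-\bar\beta\\ \beta&\bar\alpha\end{pmatrix}$, which commute with $J$. We put $\mathbf e=(1,0)^T$.

Let $\Lambda$ be the lattice of those $n\in\mathbb C$ for which $e_n=e^{nz-\bar n\bar z}$ is periodic. Write $U=\sum U_ne_n$ and $[n]=1+|n|$. Let $X_s$ be the space of potentials with $[n]^sU_n\to0$, with the supremum norm, and fix $s=10$.

We call a property of smooth potentials **generic** if the potentials lacking it lie in countably many zero sets of nonzero real analytic functions on connected open subsets of $X_s$. A generic property holds on a residual subset of $C^\infty$. It also holds almost surely for every random smooth function whose Fourier coefficients are independent and have densities on $\mathbb C$. Indeed, each zero set is covered by countably many hypersurfaces transversal to coordinate directions, and Fubini's theorem applies.

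We measure large waves by two quantities:

- $F(A,T)$ is the fraction of $T^2\times[0,T]$ on which $|u|>A$;
- $N(A,T)$ is the largest number of points of that set at mutual distances at least $A^{-1/2}$.

A wave of height $A$ will turn out to have size $O(1/A)$ in space and time, so $N$ counts it once.

## 3. Direct spectral transform

The **spectral curve** $\Sigma$ consists of the pairs $(a,b)$ for which (2) has a nonzero solution $\psi=e^{bz+a\bar z}\phi$ with periodic $\phi$. We identify $(a,b)\sim(a-\bar n,b+n)$ for $n\in\Lambda$, so that $\Sigma\subset(\mathbb C^*)^2$. Locally $\Sigma$ is given by $P=0$, where $P$ is the determinant of a finite-dimensional reduction of (2). "Nonsingular" means $dP\ne0$.

The map $J$ induces the involution $\sigma(a,b)=(\bar b,\bar a)$. At a fixed point the kernel has even dimension, so $\sigma$ fixes no nonsingular point.

### 3.1. The distant handles

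Every point can be written as $(a,n+\beta)$ with $\bar a$ and $\beta$ in the Voronoi cell of $0\in\Lambda$. A slight enlargement of this region is called the $n$-th cell.

**Lemma 1.** *On each bounded subset of $X_s$, for $|n|>R_0$, there are real analytic functions $\gamma_n=U_n+O(|n|^{-s-1})$ with the following properties.*

1. *In the $n$-th cell, $\Sigma$ is a nonsingular annulus if $\gamma_n\neq0$ (an open handle), and two transversal discs if $\gamma_n=0$ (a closed handle).*
2. *On one half of it, $b$ is a coordinate, $a=O(1/|n|)$, and $\phi=(1,\xi e_{-n})+O(1/|n|)$ with $|\xi|\le1$. Here $\langle\phi_1\rangle=1$ and $\xi=\langle\phi_2e_n\rangle$.*
3. *For an open handle this half is bounded by the circle $c_n=\{|\xi|=1\}$. For $1/2\le|\xi|\le2$,*
$$\xi\circ\sigma=-1/\bar\xi,\qquad b=b_n+\bar\gamma_n(\xi^{-1}+o(1)),\qquad a=a_n+O(\gamma_n),\qquad b_n=n+\bar a_n .$$
4. *The action $I_n=\frac1{2\pi i}\oint_{c_n}a\,db$ equals $-|\tilde\gamma_n|^2$. Here $\tilde\gamma_n$ is obtained from $\gamma_n$ by a real linear map $1+O(1/|n|)$ depending analytically on $u$.*

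*The same holds for every larger $s$.*

*Proof.* Replace $\phi_2$ by $\phi_2e_{-n}$ and put $W=Ue_{-n}$. Then
$$(\bar\partial+a)\phi_1+W\phi_2=0,\qquad(\partial+\beta)\phi_2-\bar W\phi_1=0 .$$
Let $G_1,G_2$ invert $\bar\partial+a$ and $\partial+\beta$ on the nonzero modes and annihilate constants. In the Wiener algebra, the functions $G_1W$, $G_2\bar W$ and the operators $G_1WG_2$, $G_2\bar WG_1$ have norm at most $C\sum_m|U_m|/[n-m]\le C/|n|$. A Neumann series therefore eliminates the nonzero modes. What remains is a system for the two means, with matrix
$$\begin{pmatrix}X&m_+\\ m_-&Y\end{pmatrix},\qquad X=a+O(1/|n|),\quad Y=\beta+O(1/|n|),\quad m_+=\sum_{j\ge0}(-1)^j\langle W(G_2\bar WG_1W)^j1\rangle .$$

In the $j$-th term, $2j+1$ Fourier indices of $U$ have alternating sum $n$. One of them has size at least $|n|/(2j+1)$. Bound that coefficient by the $X_s$ norm. The two remaining chains contribute at most $(C/|n|)^j$ together. Hence $m_+=U_n+O(|n|^{-s-1})$, and likewise $m_-=-\bar U_n+O(|n|^{-s-1})$. All these estimates hold with $U,\bar U$ independent, so Cauchy's inequalities give them for derivatives too.

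Use $X,Y$ as coordinates. The point $(a_n,b_n)$ where $X=Y=0$ is fixed by $\sigma$. There $m_+=:\gamma_n$ and $m_-=-\bar\gamma_n$. The curve is $XY=m_+m_-$, and $m_\pm$ have small derivatives, which gives 1.

The kernel vector $(1,\xi)$ satisfies $X=-m_+\xi$ and $Y=-m_-/\xi$. For $1/2\le|\xi|\le2$ these equations are solved by contraction. Since $J$ sends $(1,\xi)$ to $(-\bar\xi,1)$, we get 3. Where $|\xi|\le1$ we have $|X|\le(1+o(1))|Y|$, so $db\ne0$, and the argument principle gives 2.

For 4, replace the values of $m_\pm$ at $X=Y=0$ by free small parameters $\gamma,\gamma'$. The integral, taken over the boundary of the cell, is holomorphic and equals $\gamma\gamma'+O(1/|n|)$. Contracting the contour into the neck shows that it is $O(|\gamma|^2+|\gamma'|^2)$. So it is a quadratic form in $(\gamma,\gamma')$, with analytic coefficients within $O(1/|n|)$ of those of $\gamma\gamma'$. Put $\gamma'=-\bar\gamma$ and take the square root of the form. ∎

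It follows that $u$ is smooth exactly when $\gamma_n$ decays faster than every power. Moreover, for large $R$,
$$(U_n)_{|n|\le R},\qquad(\tilde\gamma_n)_{|n|>R} \tag{3}$$
are local analytic coordinates on $X_s$. Near a smooth potential they are coordinates on every $X_{s'}$, $s'>s$, since their derivative is injective and differs from the identity by a compact operator.

### 3.2. Generic curves

We call a smooth potential **simple** if its curve is nonsingular.

**Lemma 2.** *A generic smooth potential is simple.*

*Proof.* The functions $\gamma_n$ are not identically zero, so only a compact part of $(\mathbb C^*)^2$ remains to be treated. Every component of $\Sigma$ is noncompact and therefore reaches the distant cells. Hence the common zeros of $P$ and $P_a-P_b$ are isolated. Take the product of $P_a$ over those near a given point, with multiplicities. It is holomorphic in $(U,\bar U)$, regarded as independent, and vanishes exactly when $\Sigma$ has a singular point there. It suffices to show that the complex potentials with singular curve form a meagre set.

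We may assume that neither entry of the potential vanishes on an open set. By unique continuation [17], each component of a nonzero solution of (2), or of its transpose, then has a nowhere dense zero set.

Suppose the kernel has dimension $d$. The derivative of the reduced $d\times d$ matrix with respect to $U$ is given by products of such components. A complex bilinear map on $\mathbb C^d\times\mathbb C^d$ without zero divisors has an image spanning at least $2d-1$ dimensions (Hopf's lemma, see [15]). So this derivative has rank at least $2d-1$.

If $d=1$, then $\{P=0\}$ is a manifold in the product of $(\mathbb C^*)^2$ with the space of potentials. Singular points of $\Sigma$ are critical points of its Fredholm projection. If $d\ge2$, the points in question lie locally in a submanifold of codimension three, whose projection has negative index. In both cases the Sard–Smale theorem [18] gives a meagre image. ∎

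### 3.3. Half of the curve

Let $u_0$ be simple. Sections 3.3 and 4 apply equally to **finite-gap** potentials. By these we mean potentials for which $\gamma_n=0$ for $|n|>R'$, some handle with $|n|>R_0$ is open, and $\Sigma$ has no other singularities. Closed handles are then separated and carry no circle.

Choose $R$ so that the cells $|n|\le R$ contain an open handle. The quotient by $\sigma$ of this compact part of $\Sigma$ is connected and nonorientable, with one boundary component. It is therefore a disc with finitely many crosscaps. Lift analytic core curves of the crosscaps to $\sigma$-invariant circles, called **low** circles. The circles $c_n$, $|n|>R$, are called **far**. We index all circles by $n$, and put $[n]=r_n=1$ for low circles and $r_n=|\gamma_n|$ for far ones. Thus $r_n$ decays faster than every power.

The circles cut $\Sigma$ into two planar domains $\Omega$ and $\sigma\Omega$. We take $\Omega$ to be the one on which $b\to\infty$. Fill in its far holes in the $b$-plane, add $\infty$, and embed the resulting bordered planar surface in the sphere. This realizes $\Omega$ as a plane domain with coordinate $w=b+O(1/b)$. Let $w_n$ be the point corresponding to $b_n$. We orient the circles counterclockwise.

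Since $\sigma$ preserves the orientation of $c_n$, the periods of $(da,db)$ over $c_n$ are equal to their negatives. So $a,b$ are single-valued on $\Omega$, and on $c_n$
$$a\circ\sigma=\bar b-\bar\lambda_n,\qquad b\circ\sigma=\bar a+\lambda_n,\qquad \lambda_n\in\Lambda ,$$
with $\lambda_n=n$ for far circles.

Line bundles on bordered surfaces are trivial. We can thus choose a nonzero Bloch solution $\psi$ depending holomorphically on the point of $\bar\Omega$. Near infinity we take it to be the solution of Lemma 1 times a holomorphic function of $w$ equal to $1$ at $\infty$. Then
$$\psi\circ\sigma=g\,J\psi\ \text{ on }c_n,\qquad (g\circ\sigma)\,\bar g=-1,\qquad g=-\xi(1+o(1))\ \text{ on far circles}. \tag{4}$$

Let $\psi^\dagger$ be the row solution of the transposed system with inverse multipliers. The pair $\langle\psi_1^\dagger\psi_1\rangle,\langle\psi_2^\dagger\psi_2\rangle$ is a nonzero multiple of $P_a,P_b$. So we can normalize $\psi^\dagger$ as a holomorphic differential by
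$$\langle\psi_1^\dagger\psi_1\rangle=db,\qquad\langle\psi_2^\dagger\psi_2\rangle=-da .$$
This gives $\sigma^*\psi^\dagger=-g^{-1}J\psi^\dagger$. By the proof of Lemma 1, $e^{bz+a\bar z}\psi^\dagger/dw$ is bounded and tends to $\mathbf e^T$ away from the holes. The $z$-derivatives of the periodic factors of $\psi$ and $\psi^\dagger$ grow at most polynomially, by elliptic regularity.

## 4. Infinite-gap DS2 solutions

Let $\mathcal O$ be the class of holomorphic functions on $\Omega$, with $L^2$ boundary values, that grow at most polynomially on the circles and on the cell boundaries. Norms on circles are normalized by length. Solutions of the boundary problems below continue across $c_n$ to collars of fixed modulus, so for them $L^2$ bounds imply uniform bounds.

By Cauchy's formula, $h\in\mathcal O$ is a polynomial plus $\sum h_n$. The principal part $h_n$ is holomorphic outside $c_n$ and vanishes at infinity. We put $h^{(n)}=h-h_n$. Note that
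$$|h_n|\le Cr_n\|h_n\|/[n-m]\quad\text{on }c_m,\ m\ne n, \tag{5}$$
where a low index is read as $0$.

As $r_n$ decays rapidly, $h$ has an asymptotic expansion in powers of $1/w$, which represents $h^{(n)}$ uniformly in the $n$-th cell. If the expansion begins with $h_0w^{-k}$, $h_0\neq 0$, we call $k$ the **order** and $h_0$ the **leading coefficient**. The coefficient of $1/w$ is
$$\operatorname{Res}h\,dw=\sum_n\frac1{2\pi i}\oint_{c_n}h\,dw .$$

### 4.1. The scalar problem

**Lemma 3.** *Let $d_n\in L^2(c_n)$ be polynomially bounded, with $d_n\circ\sigma=-\bar d_n$. There are a unique $h\in\mathcal O$ of positive order and unique real constants $\varkappa_n$ such that*
$$h\circ\sigma-\bar h=d_n+i\varkappa_n\quad\text{on }c_n .$$

*Proof.* Consider the problem modulo imaginary constants on the exterior of a single circle. For a round circle with the antipodal map it is bijective, by Fourier series. So it is uniformly invertible for distant circles, and Fredholm of index zero for the others by deformation. By (5), the interaction between circles is compact in polynomially weighted $\ell^2$ spaces. Hence the full problem has index zero. For a homogeneous solution, $\operatorname{Re}h$ is harmonic on $\Sigma/\sigma$ and tends to zero along the cell boundaries. It vanishes by the maximum principle. ∎

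We use three consequences.

(a) If $\varpi\in\mathcal O\,dw$ has positive order, satisfies $\sigma^*\varpi=-\bar\varpi$ on the circles, and has zero periods, then $\varpi=0$. Indeed, apply uniqueness to $i\int\varpi$.

(b) There is a function $f=2ib^2+O(1/w)$ in $\mathcal O$ with $f\circ\sigma=\bar f+i\omega_n$ on $c_n$. The real numbers $\omega_n$ are the **frequencies**. The principal parts of $f$ and $a$ decay rapidly. So, writing the expansions as $a\simeq\sum_{j\ge1} h_jb^{-j}$ and $f\simeq2ib^2+\sum_{j\ge1}f_jb^{-j}$, we have to all orders
$$\omega_n\simeq2\operatorname{Im}f(b_n),\qquad b_n\simeq n+\overline{a(b_n)} . \tag{6}$$
In particular $\omega_n=4\operatorname{Re}n^2+O(1)$.

(c) For $p\in\Omega$ there is a function $B_p=(w-w(p))e^{h}$ in $\mathcal O$ with $B_p\circ\sigma=e^{i\vartheta_n(p)}\bar B_p$ on $c_n$. Here $h$ is bounded, and $h$ and $\vartheta_n$ depend smoothly on $p$.

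### 4.2. The vector problem

Let $\mathbb T$ be the product of one copy of $\mathbb R/2\pi\mathbb Z$ for each circle, and let $\mathbb P$ be its Haar probability measure. Space-time acts on $\mathbb T$ by
$$\varphi^{z,t}_n=\varphi_n-2\operatorname{Im}(\lambda_nz)-\omega_nt .$$
For $\varphi\in\mathbb T$ consider columns $\chi\in\mathcal O^2$ and rows $\rho\in\mathcal O^2dw$ satisfying
$$\chi\circ\sigma=e^{i\varphi_n}gJ\chi,\qquad\sigma^*\rho=-e^{-i\varphi_n}g^{-1}J\rho\qquad\text{on }c_n . \tag{7}$$
We call $\rho$ a dual solution. The quaternions act on $\chi$ from the left and on $\rho$ from the right. The condition on $\rho/dw$ has the same form as that on $\chi$, with $\varphi_n$ replaced by a constant minus $\varphi_n$. Since $\sigma^*(\rho\chi)=-\overline{\rho\chi}$, each number $\frac1{2\pi i}\oint_{c_n}\rho\chi$ is real.

We write the first condition in (7) as $\Pi_n(\varphi_n)\chi=0$.

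For a low circle, let $\iota\chi=(gJ\chi)\circ\sigma$. This is an antilinear involution, and we put $\Pi_n=(1-\iota)e^{-i\varphi_n/2}$, with values in $\ker(1+\iota)$. Up to compact operators, $\iota$ exchanges the interior and exterior Hardy spaces. So $\Pi_n$ is Fredholm on principal parts.

For a far circle, the limiting condition on $\chi=\sum\hat\chi_k\xi^k$ is
$$(-1)^k\hat\chi_k=-e^{i\varphi_n}J\hat\chi_{1-k}.$$
It determines the principal part, $k\ge1$, from the rest. After increasing $R$, we can therefore let $\Pi_n$ be the projection onto principal parts along the solutions of (7). It is uniformly bounded, together with its $\varphi_n$-derivatives. For a constant vector $v$,
$$\Pi_nv=-e^{i\varphi_n}\xi\,Jv+o(|v|), \tag{8}$$
and this formula may be differentiated in $\varphi_n$.

Let $\mathcal H$ be the space of sums $\chi=\sum\chi_n$ with $\sum[n]^{-2M_0}\|\chi_n\|^2<\infty$, where $M_0\ge10$. Put
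$$T(\varphi)\chi=(\Pi_n(\varphi_n)\chi)_n ,$$
with the same weights on the target. The far components are $\chi_n+\Pi_n\chi^{(n)}$, and $\chi^{(n)}=O(\|\chi\|/|n|)$ by (5). Hence $T$ is an $\mathbb H$-linear Fredholm operator, continuous on the compact group $\mathbb T$ (up to signs of its low components).

The operator $T$ is smooth in each finite set of phases. It is also differentiable along space-time to any prescribed order if $M_0$ is large. Its kernel is the space of solutions of positive order, and is independent of $M_0$.

**Lemma 4.**

1. *The cokernel of $T(\varphi)$ consists of the real functionals $\Lambda_\rho$ given by the dual solutions $\rho$ of positive order. The $n$-th component of $\Lambda_\rho$ sends $\Pi_n\chi$ to $\operatorname{Im}\frac1{2\pi i}\oint_{c_n}\rho\chi$.*
2. *Every nonzero solution or dual solution has finite order.*
3. *$T(0^{z,0})$ is invertible for all $z$. In particular $T$ has index zero.*

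*Proof.* 1. Every real functional on the target has this form, for $L^2$ boundary data $\rho$ satisfying (7). If it annihilates the range, test it on $v/(w-w')$ with $w'$ in a hole. The Cauchy integral of $\rho$ then vanishes in the holes, so $\rho$ extends holomorphically to $\Omega$. Its regular parts are bounded, and so are its principal parts, by the far boundary conditions. The converse is the residue formula.

2. Suppose that $\chi\ne0$ has zero expansion. Then for every $K$ the function $B_p^K\chi$ belongs to $\ker T(\varphi+K\vartheta(p))$, and vanishes to order at least $K$ at $p$. The unit kernel vectors of a compact Fredholm family form a compact set. A limit of the normalized functions would vanish to infinite order at $p$, which is impossible. The dual case is identical.

3. Multiply $\partial_x^j\psi$ by $e^{-bz-a\bar z}$, and $\partial_x^j\psi^\dagger$ by $e^{bz+a\bar z}$. We obtain solutions and dual solutions at $0^{z,0}$, with leading terms $\mathbf e\,w^j$ and $\pm\mathbf e^Tw^jdw$. Let a kernel element have leading term $\chi_0w^{-k}$. Pair it with the dual solution for $j=k-1$, multiplied by $x\in\mathbb H$. The residue is real, so $\operatorname{Im}(\mathbf e^Tx\chi_0)=0$ for all $x$. This forces $\chi_0=0$, a contradiction. The same argument excludes a cokernel. ∎

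### 4.3. The solutions

The **singular set** is the compact set $Z=\{\varphi:T(\varphi)\text{ is not invertible}\}$. For $\varphi\notin Z$ there is a unique solution
$$\chi=\mathbf e+G\mathbf e/w+\dots,\qquad G=G(\varphi)\in\mathbb H .$$
We define
$$\mathcal U(\varphi)=2\,\overline{G_{21}(\varphi)},\qquad u^\varphi(z,t)=\mathcal U(\varphi^{z,t}). \tag{9}$$
At points of $Z$ we put $|\mathcal U|=\infty$.

**Lemma 5.** *Wherever $\varphi^{z,t}\notin Z$, the function $u^\varphi$ is smooth and satisfies the differential equations in (1). On every time interval free of singular points, also $\langle q\rangle=0$. Moreover $u^0(\cdot,0)=u_0$.*

*Proof.* Put $E=bz+a\bar z+tf$ and $\Psi=\chi(\varphi^{z,t})e^E$. Then $\Psi$ satisfies (7) with the fixed phases $\varphi$, and
$$\Psi\simeq e^{bz+2ib^2t}\Big(1+\sum\alpha_jb^{-j},\ \sum\beta_jb^{-j}\Big),\qquad\beta_1=\bar U .$$
Real derivatives and $\mathbb H$-valued coefficients preserve (7). Any expression obtained in this way which is $O(1/b)e^E$ vanishes.

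This gives first the system (2), and hence
$$\bar\partial\alpha_1=-|U|^2,\qquad\beta_{j+1}=\bar U\alpha_j-\partial\beta_j .$$
It then gives
$$\begin{aligned}\Psi_{1,t}&=2i\partial^2\Psi_1+2iU\bar\partial\Psi_2-2i(\bar\partial U)\Psi_2-4i(\partial\alpha_1)\Psi_1,\\ \Psi_{2,t}&=-2i\bar\partial^2\Psi_2+2i\bar U\partial\Psi_1-2i(\partial\bar U)\Psi_1+4i\,\overline{\partial\alpha_1}\,\Psi_2 .\end{aligned}$$
The coefficient of $1/b$ in the last equation yields
$$U_t=2i(\partial^2+\bar\partial^2)U-8i\operatorname{Re}(\partial\alpha_1)U .$$
This is (1) with $q=-4\operatorname{Re}\partial\alpha_1=-4\operatorname{Re}\partial G_{11}$. For $\varphi=0$ and $t=0$, uniqueness gives $\Psi=\psi$. ∎

## 5. Independence of the frequencies

The actions $I_n=\frac1{2\pi i}\oint_{c_n}a\,db$ are real, and analytic in $u$ for low circles too. Inserting the expansions into (2) determines each $h_j$ recursively as a polynomial functional of $u$, continuous on some $X_{s'}$. The functional $H=4\operatorname{Re}h_3$ is continuous on $X_s$.

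For a smooth variation $\delta u$, pair the variation of (2) with $\psi^\dagger$. We get
$$\varpi:=\delta a\,db-\delta b\,da=-\Big\langle\psi^\dagger\begin{pmatrix}0&\delta U\\-\delta\bar U&0\end{pmatrix}\psi\Big\rangle . \tag{10}$$
So $\varpi\in\mathcal O\,dw$, and $\sigma^*\varpi=-\bar\varpi$ on the circles. Its periods are $2\pi i\,\delta I_n$. The same pairing applied to the formal series shows that $\varpi\simeq\sum\delta h_jb^{-j}db$.

Changing variables by $\sigma$ gives $2\operatorname{Im}\frac1{2\pi i}\oint_{c_n}f\varpi=\omega_n\delta I_n$. Summing over $n$,
$$dH=\sum_n\omega_n\,dI_n . \tag{11}$$
This extends to variations in $X_s$ by continuity.

**Lemma 6.** *Let $u_*$ be finite-gap, with closed handles exactly for $|n|>R'$. The differentials of its finitely many actions are independent on the manifold $\mathcal M=\{\tilde\gamma_n=0\text{ for }|n|>R'\}$.*

*Proof.* By (3), $\dim\mathcal M=2N$, where $N$ is the number of lattice points with $|n|\le R'$. Let $N'$ be the number of circles. The compactified curve has genus $N'-1$, so $da+db$ has $2N'$ zeros, all in the cells $|n|\le R'$. They are the common zeros of $P$ and $P_a-P_b$. Along the path $\tau u_*$, $0\le\tau\le1$, no such zero crosses the boundary of this part of the curve. At $\tau=0$ each of the $N$ nodes contributes two. Hence $N'=N$.

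It now suffices to show that the kernel of $(dI_n)$ on $T_{u_*}\mathcal M$ has dimension at most $N$. For $\delta u$ in this kernel, $\varpi=0$ by (a). So the Bloch solution has local holomorphic first variations with unchanged multipliers. Near infinity, Lemma 1 provides one that is $O(1/w)e^{bz+a\bar z}$, because the handles there stay closed.

Two local variations differ by a holomorphic multiple of $\psi$. They can therefore be patched to a global variation $\delta\psi$ with the same behaviour at infinity. On $c_n$ we have
$$\delta\psi\circ\sigma-gJ\delta\psi=d_n\,\psi\circ\sigma,\qquad d_n\circ\sigma=-\bar d_n .$$
By Lemma 3, adding a multiple of $\psi$ makes each $d_n$ a constant $i\varkappa_n$. This is the linearization of (7) in the phases. By Lemma 4(3), $\delta u=\sum\varkappa_n\,\partial u^\varphi/\partial\varphi_n$ at $\varphi=0$, $t=0$. ∎

**Lemma 7.** *For a generic smooth potential the frequencies are rationally independent.*

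*Proof.* First we show that the $\omega_n$ with large $|n|$ determine all the $h_j$. Suppose two potentials have the same distant frequencies, and $j$ is the first index for which $\delta h_j:=h_j-h_j'\ne0$. By (6),
$$8\operatorname{Re}\big(\overline{\delta h_j}\,n\bar n^{-j}\big)+2\operatorname{Im}\sum_{i\ge1}(f_i-f_i')b_n^{-i}=O(|n|^{-j}).$$
The terms with $i<j-1$ must vanish successively. At order $|n|^{1-j}$, the first term has angular frequency $j+1$, and the second has angular frequency $j-1$ or is absent. The directions of lattice points are dense, so these terms cannot cancel. This is a contradiction.

Now take a small ball of $X_s$ around a simple potential, on which the low circles continue and (3) are coordinates. Fix an integer vector $k\ne0$ of finite support. Finite-gap potentials with arbitrarily large $R'$ are dense in the ball. Choose one with $R'$ beyond the support of $k$.

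By Lemma 6, outside the zero set of a nonzero analytic Gram determinant there are local coordinates consisting of:

- the actions in the cells $|n|\le R'$;
- finitely many further functions;
- the $\tilde\gamma_n$ with $|n|>R'$.

By (11), at simple potentials $k\cdot\omega=VH$, where $V=\sum k_n\partial/\partial I_n$. It remains to show that the analytic function $VH$ vanishes on no open set.

Suppose that it does. Choose a new finite-gap potential $u_*$ in that open set, and use the corresponding coordinates around $u_*$. Simple potentials are dense there, so again $VH=0$. At simple potentials, (11) expresses every $\omega_n$ as a derivative of $H$: with respect to $I_n$, or with respect to $-|\tilde\gamma_n|^2$ at fixed argument. These derivatives commute with $V$. So all the $\omega_n$, and hence all the $h_j$, are constant along the lines of $V$ through simple potentials.

Simple potentials approximate $u_*$ in every $X_{s'}$. Therefore $Vh_j=0$ at $u_*$ for all $j$. At $u_*$, the differential (10) for $\delta u=V$ is meromorphic at infinity with zero expansion, so it vanishes. But its periods are $2\pi ik_n$, and $k\ne0$. ∎

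## 6. The singular set

From now on $u_0$ is simple, so that all $r_n$ are positive. We write $\partial_n=\partial/\partial\varphi_n$.

### 6.1. Finite-dimensional reduction

Fix $\varphi^0\in Z$. Let $K=\ker T(\varphi^0)$ have quaternionic dimension $d$. Choose $d$ points of $\Omega$ at which evaluation is bijective on $K$, and let $K'$ consist of the elements of $\mathcal H$ vanishing at these points. Choose also an $\mathbb H$-linear complement $K''$ of the range of $T(\varphi^0)$. Let $S$ be the partial inverse of $T(\varphi^0)$, with kernel $K''$ and range $K'$.

For $\varphi$ near $\varphi^0$ and $v\in K$, there is a unique $v(\varphi)\in v+K'$ such that
$$M(\varphi)v:=T(\varphi)v(\varphi)\in K'' .$$
Thus $M$ is a $d\times d$ quaternionic matrix, $M(\varphi^0)=0$, and $Z$ is locally the set where $M$ is singular. For $\rho$ in the cokernel at $\varphi^0$, put $F_{\rho,v}=\Lambda_\rho(Mv)$.

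Let $v$ and $\rho$ have orders $k$ and $l$, and leading coefficients $v_0$ and $\rho_0$. Define
$$\Theta_n=e^{i\varphi^0_n}\,\bar\gamma_n\,(\rho_0Jv_0)\,w_n^{-l}\,\bar w_n^{-k}.$$
We claim that at $\varphi^0$, with $F=F_{\rho,v}$,
$$\partial_nF=-\frac1{4\pi i}\oint_{c_n}\rho v\qquad\text{for every }n, \tag{12}$$
and that for far $n\to\infty$ and $m\ne n$,
$$\partial_nF=-\operatorname{Re}\Theta_n+o(r_n|n|^{-k-l}),\qquad\partial_n^2F=\operatorname{Im}\Theta_n+o(r_n|n|^{-k-l}),\qquad|\partial_n\partial_mF|\le\frac{Cr_nr_m}{|n|}. \tag{13}$$

Indeed, put $T_n=\partial_nT$. Differentiating the reduction gives
$$\partial_nv=-ST_nv,\qquad\partial_nF=\Lambda_\rho T_nv,\qquad\partial_n\partial_mF=\Lambda_\rho\big(\delta_{nm}\,\partial_n^2T\,v-T_nST_mv-T_mST_nv\big).$$
On $c_n$, the function $e^{i(\varphi_n-\varphi_n^0)/2}v$ satisfies the condition for $\varphi_n$. This gives (12).

For far $n$, the operator $T_n$ involves only the regular part on $c_n$. The main terms in (13) therefore follow from (8) and $\xi\approx\bar\gamma_n/(w-w_n)$. The remaining terms are controlled by two estimates, valid for $y$ supported in the far component $n$:
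$$|\Lambda_\rho y|\le Cr_n|n|^{-l}\|y\|_{c_n},\qquad \|Sy-y\|_{\mathcal H}\le Cr_n\|y\|_{c_n}/|n| . \tag{14}$$
The first follows from Lemma 4(1). For the second, (5) shows that both $Ty-y$ and the values of $y$ at the $d$ chosen points obey the stated bound.

**Lemma 8.** *Let $\rho,v\ne0$. Either $\partial_nF_{\rho,v}(\varphi^0)\neq0$ for some $n$, or the Hessian of $F_{\rho,v}$ at $\varphi^0$ has invertible principal submatrices of every size.*

*Proof.* If all first derivatives vanish, then $\rho v=0$ by (12) and (a). In particular $\rho_0v_0=0$. Since $v_0,Jv_0$ is a basis of $\mathbb C^2$, we have $\rho_0Jv_0\ne0$. By (13), $|\partial_n^2F|\asymp r_n|n|^{-k-l}$ for large $|n|$. Divide the $(n,m)$ entry of the Hessian by $|\partial_n^2F\,\partial_m^2F|^{1/2}$. The off-diagonal entries then tend to zero as $|n|,|m|\to\infty$. ∎

### 6.2. The normal form

Let $Z_1\subset Z$ be the set where $d=1$ and the derivatives $\partial_nM$ span $\mathbb H$. It is relatively open in $Z$ and has codimension four. In a local chart it carries the Gelfand–Leray measure $\delta(M)\,d\mathbb P$, defined by the coarea formula in a finite set of phases and Fubini's theorem in the others. The zero set of a function with a nonzero derivative along $Z_1$ is null for this measure.

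**Lemma 9.** *There is a relatively open subset $Z^*\subset Z_1$ of full measure near which*
$$\mathcal U=\frac{2\mu}{|\zeta|^2+|\mu|^2}. \tag{15}$$
*The complex functions $\zeta,\mu$ are as regular as $T$, and they define $Z^*$ transversally. On $Z^*$, their derivatives along space-time satisfy*
$$\partial_z\zeta=1,\qquad\partial_{\bar z}\zeta=\partial_z\mu=\partial_{\bar z}\mu=0,\qquad\partial_t\mu\ne0 . \tag{16}$$

*Proof.* Let $\varphi^0\in Z_1$. For far $n$, add to $\partial_n$ a combination of four fixed coordinate derivatives so as to obtain a vector $D_n$ tangent to $Z_1$. By (13), the added coefficients are $O(r_n|n|^{-k-l})$.

Let $\ell'(\varphi)\in\mathbb H$ be defined by $\operatorname{Res}v(\varphi)dw=\ell'\mathbf e$. By (8) and (14), $|\partial_n\ell'|\asymp r_n|n|^{-k}$. Hence $D_n\ell'\ne0$ for large $|n|$, and $k=1$ almost everywhere on $Z_1$. The same argument for the dual problem shows that $l=1$ almost everywhere.

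Assume $k=l=1$, and identify $K$ and $K''$ with $\mathbb H$. Let $\chi^r\in\mathbf e+K'$ satisfy $T\chi^r=\ell\in K''$. Then $\Lambda_\rho\ell=\operatorname{Im}(\rho_0\mathbf e)$ at $\varphi^0$, so $\ell\ne0$. The solution of Section 4.3 is $\chi^r-\ell M^{-1}v(\varphi)$. Therefore $G+\ell M^{-1}\ell'$ is regular, and so is
$$G^{-1}=-\ell'^{-1}M\ell^{-1}+O(|M|^2).$$
Write
$$-G^{-1}=\begin{pmatrix}\zeta&-\mu\\ \bar\mu&\bar\zeta\end{pmatrix}.$$
Then (9) becomes (15).

By (12) and the change of variables used for (11), the derivative of $F_{\rho,v}$ along a spatial displacement $z$ is
$$\operatorname{Im}\operatorname{Res}\,(bz+a\bar z)\rho v=\operatorname{Im}(z\rho_0v_0).$$
The equation for the coefficient $x=-\ell M^{-1}$ is therefore, to leading order, $\operatorname{Im}\rho_0(\mathbf e+z\,xv_0)=0$ for every $\rho_0$. Thus $G\mathbf e\sim-\mathbf e/z$, which gives the spatial identities in (16).

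It follows that the real linear functionals of $d\mu$ are the forms $dF_{\rho,v}$ with $\rho_0v_0=0$. For such $\rho$ the number $\rho_0Jv_0$ can take any complex value. By (13),
$$\partial_n\partial_tF=-\omega_n\big(\operatorname{Im}\Theta_n+o(r_n|n|^{-2})\big)+O(r_n/|n|).$$
By (14), the derivatives $\partial_n\ell$ and $\partial_n\ell'$ are $O(r_n/|n|)$, as are the coefficients added to form $D_n$. Let $n\to\infty$ with $|\omega_n|\asymp|n|^2$. Then $|D_n\partial_t\mu|\asymp r_n$. So $\partial_t\mu\ne0$ almost everywhere.

We let $Z^*$ be the subset of $Z_1$ where $k=l=1$ and $\partial_t\mu\neq0$. ∎

The functions $\zeta,\mu$ are defined by $G$ alone. So
$$d\mathfrak m=\delta(\zeta)\,\delta(\mu)\,d\mathbb P$$
is a well-defined measure on $Z^*$. It is nonzero exactly when $Z_1\neq\emptyset$.

### 6.3. The degenerate points are negligible

Put $\Delta(\varphi)=\|T(\varphi)^{-1}\|^{-1}$, with $\Delta=0$ on $Z$. This function is continuous, and Lipschitz along space-time. Also $|\mathcal U|\le C/\Delta$.

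**Lemma 10.** *We have $\mathbb P\{\Delta\le\delta\}\le C\delta^4$. For every $\varepsilon>0$, the compact set $Z\setminus Z^*$ has an open neighbourhood $\mathcal W$ such that*
$$\mathbb P(\mathcal W\cap\{\Delta\le\delta\})\le\varepsilon\delta^4\qquad\text{for all small }\delta .$$

*Proof.* By compactness we may work near one point $\varphi^0\in Z$. There $\Delta$ is comparable to the least singular value of $M$. Suppose $|Mv|\le\delta$ for a unit vector $v$. Then $|Mv'|\le C\delta$ for all unit vectors $v'$ within $\delta$ of the line $\mathbb Hv$, and these have volume of order $\delta^{4d-4}$. So it suffices to estimate
$$\delta^{-4d}\int_{|v|=1}\mathbb P\{|Mv|\le\delta\}\,dv . \tag{17}$$

*Step 1: small gradients.* Put $L=16d+1$. By Lemma 8 and compactness of the unit spheres, there are a finite set of phases and a neighbourhood of $\varphi^0$ with the following property. For each unit pair $(\rho,v)$, the gradient $\nabla F_{\rho,v}$ in those phases is either bounded below, or has $L$ components forming a bi-Lipschitz function of $L$ phases. The constants are uniform. Hence
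$$\mathbb P\{|\nabla F_{\rho,v}|\le\eta\}\le C\eta^L .$$
Put $\eta(\varphi)=\min_{\rho,v}|\nabla F_{\rho,v}(\varphi)|$. An $\eta$-net of pairs gives $\mathbb P\{\eta(\varphi)\le\eta\}\le C\eta^{L-8d}$.

In each finite-dimensional slice, cover the shell $\eta/2<\eta(\varphi)\le\eta$ by balls of radius $c\eta$ with bounded overlap. On each ball $\eta(\varphi)\le2\eta$. Moreover, for every unit $v$, the map $Mv$ expands distances by at least $\eta/4$ along the translates of some $4d$-dimensional subspace. So $\{|Mv|\le\delta\}$ occupies a fraction at most $C(\delta/\eta^2)^{4d}$ of the ball.

The shell therefore contributes at most $C\eta^{L-16d}=C\eta$ to (17). Summing over dyadic shells, the region $\eta(\varphi)\le\eta_0$ contributes at most $C\eta_0$, uniformly in $\delta$. This proves the first assertion.

*Step 2: the remaining region.* Where $\eta(\varphi)\ge\eta_0$, every map $\varphi\mapsto M(\varphi)v$ is a submersion. By the coarea formula, the upper limit of the contribution of a closed set to (17) is bounded by a constant times the Gelfand–Leray measure of its part in
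$$\mathcal Y=\{(\varphi,v):M(\varphi)v=0,\ |v|=1\}.$$
So it remains to show that the part of $\mathcal Y$ over $Z\setminus Z^*$, with $\eta(\varphi)>0$, is null.

The set $\mathcal Y$ is the set of normalized kernel vectors of $T$, and its null sets do not depend on the reduction. We may thus centre the reduction at the point under consideration. If $d=1$, Lemma 9 applies.

Let $d\ge2$. We claim that $dM$ has rank greater than $4d$. Leading coefficients lie in $\mathbb C^2$, which is a quaternionic line. Hence $K$ contains elements $v,v'$ of orders $k<k'$. Let $l$ be the least order in the cokernel.

The map $d(Mv')$ is onto. If $dM$ had rank $4d$, the two maps would have the same kernel, and (13) would give
$$|\partial_nM|\le C|\partial_nMv'|\le Cr_n|n|^{-k'-l}.$$
But multiplying a dual solution of order $l$ by a suitable unit quaternion makes $\Theta_n$ real and of size $r_n|n|^{-k-l}$ for the vector $v$. This contradicts (13) and proves the claim.

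Consequently $M$ has a nonzero derivative along $\mathcal Y$. The part of $\mathcal Y$ where the kernel has dimension $d$ lies locally in a hypersurface, and is null. Countably many such neighbourhoods suffice. ∎

## 7. Counting the waves

Define
$$\kappa=\frac{8\pi^2}{3}\,\mathfrak m(Z^*),\qquad\nu=4\int_{Z^*}|\partial_t\mu|\,d\mathfrak m . \tag{18}$$

**Lemma 11.** *Suppose that the frequencies are rationally independent. Then $\kappa$ and $\nu$ are finite, and statements 1–3 of Theorem 1 below hold for $u^\varphi$, for every $\varphi\in\mathbb T$.*

*Proof.* By the Kronecker–Weyl theorem, the time flow on $\mathbb T$ is uniquely ergodic. Fix $\varepsilon$ and take $\mathcal W$ from Lemma 10. Let $\theta:\mathbb T\to[0,1]$ be continuous, equal to zero near $Z\setminus Z^*$, and equal to one outside a compact subset of $\mathcal W$.

*Amplitudes.* The set $\{2|\mu|>A(|\zeta|^2+|\mu|^2)\}\subset\mathbb C^2$ has volume
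$$A^{-4}\int_0^2\pi(2r-r^2)\,2\pi r\,dr=\frac{8\pi^2}{3}A^{-4}.$$
By (15) and the coarea formula,
$$A^4\int_{|\mathcal U|>A}\theta\,d\mathbb P\to\frac{8\pi^2}3\int\theta\,d\mathfrak m .$$
The weight $1-\theta$ contributes at most $C\varepsilon$, by Lemma 10. That lemma also shows that $\mathfrak m$ is finite. Hence
$$\mathbb P\{|\mathcal U|>A\}=(\kappa+o(1))A^{-4}. \tag{19}$$
The lower and upper limits of $F(A,T)$ lie between the measures of the open set $\{|\mathcal U|>A\}\setminus Z$ and of the closed set $\{|\mathcal U|\ge A\}\cup Z$. Since $Z$ is null, statement 1 follows.

*Waves near degenerate points.* Consider separated points with $|u|>A$ whose phases lie in the support of $1-\theta$. The balls of radius $1/A$ around them are disjoint. On these balls $\Delta\le C/A$, and for large $A$ the phase stays in a compact subset of $\mathcal W$. By unique ergodicity and Lemma 10, there are at most $CA^3\cdot\varepsilon A^{-4}=C\varepsilon/A$ such points per unit volume.

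*The other waves.* Near the compact set $Z\cap\operatorname{supp}\theta$, call a point a **crest** if
$$\zeta=0,\qquad\operatorname{Re}(\bar\mu\,\partial_t\mu)/|\partial_t\mu|=0 .$$
By (16), the Jacobian of these three equations in $(x,y,t)$ has absolute value $|\partial_t\mu|$ on $Z^*$. So the crests form a cross-section of the space-time action, and distinct crests on an orbit are a fixed distance apart.

At a crest, $\mu=i\eta\,\partial_t\mu/|\partial_t\mu|$ with $\eta$ real, and the height is $h=2/|\eta|$. A point with $|u|>A$ has $(|\zeta|^2+|\mu|^2)^{1/2}<2/A$. By (16), it lies within $O(1/A)$ of a crest with $h\ge(1-o(1))A$. Conversely, every crest with $h>A$ supplies one separated point. Up to a factor $1+o(1)$ in $A$, we are therefore counting the crests with $|\eta|<2/A$.

Apply unique ergodicity in flow boxes around the cross-section. The number of these crests per unit volume, weighted by $\theta$, has lower and upper limits
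$$\frac4A\Big(\int\theta\,|\partial_t\mu|\,d\mathfrak m+o(1)\Big).$$
Apply the same count to cutoffs supported in $\mathcal W$ and vanishing near $Z\setminus Z^*$. Comparison with the preceding bound gives $\int_{\mathcal W}|\partial_t\mu|\,d\mathfrak m\le C\varepsilon$. Thus $\nu$ is finite, and letting $\varepsilon\to0$ proves statement 2.

*Profile.* Put $(z,t)=(z_0,t_0)+(z',t')/h$ at a crest $(z_0,t_0)$. Taylor's formula and (16) give
$$h\zeta=z'+ct'+o(1),\qquad h\mu=e^{i\alpha}(2+iVt')+o(1),$$
where $c=\partial_t\zeta$ and $|V|=|\partial_t\mu|$. These estimates are uniform over the crests in the support of $\theta$. Crests with $\eta=0$ have zero frequency. Substituting in (15) proves statement 3. ∎

## 8. The doubly periodic Cauchy problem of AWs

For the background $u=1$, the unstable modes are the wave vectors with $0<|\vec k|<2$. Put $c(\vec k)=\sqrt{1-|\vec k|^2/4}$.

We call an unstable mode **nondegenerate** if no unit circle through $0$ and $\vec k$ contains a third wave vector. This says that the corresponding resonant points are double points, as is assumed in [1].

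**Lemma 12.** *Suppose that two nondegenerate unstable modes $\vec k_1,\vec k_2$, forming an angle $\theta$, satisfy*
$$|c(\vec k_1)-c(\vec k_2)|<|\sin\theta|<c(\vec k_1)+c(\vec k_2). \tag{20}$$
*Then $Z_1\ne\emptyset$ for every simple $u_0$ sufficiently close to $1$ in $X_s$.*

*Proof. Step 1: a criterion.* For $p\in\Sigma$ with $\psi(p)|_{z=0}\ne0$, define $Y(p)\in\mathbb H$ by
$$\psi_x(p)=Y(p)\psi(p)\quad\text{at }z=0 .$$
It is independent of the normalization of $\psi$, and $Y(\sigma p)=Y(p)$.

Take distinct $p_1,p_2\in\Omega$, and put $\varphi=-\vartheta(p_1)-\vartheta(p_2)$. Multiplication by $B_{p_1}B_{p_2}$ identifies $\ker T(\varphi)$ with the solutions at phase $0$ that grow like $O(w)$ and vanish at $p_1,p_2$. By Lemma 4(3), the solutions of that growth are $x_1\psi_x+x_0\psi$ with $x_0,x_1\in\mathbb H$. So $\varphi\in Z$ exactly when $Y(p_1)=Y(p_2)$, and then $d=1$.

Suppose, in addition, that $Y(p_1)-Y(p_2)$ has invertible derivative in the four real parameters $(p_1,p_2)$. We claim that $\varphi\in Z_1$. Let the derivative of $M$ vanish along a path $p_j(\epsilon)$. Then $v(\varphi(\epsilon))$ satisfies (7) up to $O(\epsilon^2)$. Its product with $B_{p_1}B_{p_2}$ is therefore within $O(\epsilon^2)$ of some $x_1\psi_x+x_0\psi$, with $x_1$ bounded away from zero. This product vanishes at both points, so $Y(p_1)-Y(p_2)=O(\epsilon^2)$. Hence the path has zero velocity, which proves the claim.

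*Step 2: the background.* For $u=1$ the Bloch solutions are $\psi_\tau=e^{z/2\tau-\tau\bar z/2}(1,\tau)$. An unstable mode corresponds to a resonant pair $\tau,\tau'=e^{i(\theta_j\pm\phi_j)}$ with $\cos\phi_j=c_j:=c(\vec k_j)$. The pair $-\tau,-\tau'$ corresponds to the same mode, and $|\sin(\theta_1-\theta_2)|=|\sin\theta|$.

At $z=0$, the derivative $\partial_x$ acts on the span of $\psi_\tau,\psi_{\tau'}$ as $L_1+iL_2$, where
$$L_1=\cos\theta_j\begin{pmatrix}0&-e^{-i\theta_j}\\ e^{i\theta_j}&0\end{pmatrix},\qquad L_2=c_j\begin{pmatrix}-ie^{-i\theta_j}&0\\0&ie^{i\theta_j}\end{pmatrix}.$$
Both matrices are quaternions. For a vector $v\neq0$ we have $iv=\mathbf nv$ for a unique unit imaginary quaternion $\mathbf n$, and $[v]\mapsto\mathbf n$ is a diffeomorphism $\mathbb{CP}^1\to S^2$. So the values $Y=L_1+L_2\mathbf n$, over all superpositions of the pair, parametrize a round sphere. In the coordinates $(\alpha,\beta)$ on $\mathbb H$ it is
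$$\alpha\in e^{-i\theta_j}\mathbb R,\qquad|\alpha|^2+\Big|\beta-\frac{1+e^{2i\theta_j}}2\Big|^2=c_j^2 .$$
The two spheres can meet only where $\alpha=0$. There they give circles of radii $c_1,c_2$ whose centres are $|\sin\theta|$ apart. Thus (20) says exactly that the spheres intersect transversally.

The pure wave $\psi_\tau$ gives the point $\beta=(1-\tau^2)/2$. The circle $|\beta-\frac12|=\frac12$ meets each of our two circles only in its two points of this kind. If an intersection point came from a pure wave, the two resonant pairs would thus share a point up to sign. This would be a triple point, contrary to nondegeneracy. So each intersection point comes from two superpositions with all coefficients nonzero.

*Step 3: perturbation.* Near each of the two double points, reduce (2) to a $2\times2$ matrix depending analytically on $(a,b)$ and $u_0$. For $u_0=1$ it is diagonal. Its two entries are local coordinates, because the branches have different slopes $\tau^2\neq\tau'^2$.

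Prescribe a kernel vector with both components nonzero. The implicit function theorem gives a point $p_j\in\Sigma(u_0)$ with that kernel vector, depending holomorphically on the ratio of the components. As $u_0\to1$, the maps $Y(p_j)$ converge locally in $C^1$ to the parametrizations of Step 2. The transversal intersection therefore persists.

Replace $p_j$ by $\sigma p_j$ if necessary. If $p_j$ lies on a low circle, move that circle slightly; this changes neither the frequencies nor $\mathcal U$. Step 1 now applies. ∎

**Example.** For the periods $L_x=2\pi/1.2$, $L_y=2\pi/1.4$ considered in [1], the two coordinate modes are nondegenerate. We have $c_1=0.8$, $c_2=\sqrt{0.51}$ and $\sin\theta=1$, so (20) holds.

For the two coordinate modes on a square torus of side $L$, condition (20) reads $L>2\pi/\sqrt3$. This agrees with the range in which the blow-up parameter computed in [2] is real. By scaling, on any fixed torus the hypotheses hold for all sufficiently large background amplitudes outside a discrete set.

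## 9. Summary of the results of the paper

For a simple potential $u_0$, we call $u=u^0$, given by (9), the solution of the Cauchy problem. Statement 5 below shows that it is the classical solution as long as that exists. After a possible blow-up, it is the limit of globally smooth solutions.

**Theorem 1.** *Let $T^2$ be any flat torus. There is a set $\mathcal G\subset C^\infty(T^2)$ which is residual, and which has probability one for every random smooth function whose Fourier coefficients are independent and have densities. For each $u_0\in\mathcal G$, the constants $\kappa,\nu$ in (18) are finite, and the solution of (1) has the following properties.*

1. ***Amplitude distribution.*** *As $T\to\infty$, the lower and upper limits of $F(A,T)$ are both*
$$(\kappa+o(1))\,A^{-4}\qquad(A\to\infty).$$

2. ***Frequency of AWs.*** *As $T\to\infty$, the lower and upper limits of $N(A,T)/(T\,|T^2|)$ are both*
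$$(\nu+o(1))\,A^{-1}\qquad(A\to\infty).$$

3. ***Profile.*** *Suppose $\nu>0$. Let $\varepsilon>0$ and let $A$ be sufficiently large. As $T\to\infty$, all but a fraction $\varepsilon$ of the waves counted by $N(A,T)$ have a crest $(z_0,t_0)$ of height $h\ge(1-\varepsilon)A$ at which*
$$\left|\frac1h\,u\Big(z_0+\frac{z'}h,\ t_0+\frac{t'}h\Big)-\frac{2e^{i\alpha}(2+iVt')}{|z'+ct'|^2+4+V^2t'^2}\right|<\varepsilon\qquad\text{for }|z'|,|t'|\le1/\varepsilon .$$
*The parameters $\alpha\in\mathbb R$, $V\in\mathbb R\setminus\{0\}$ and $c\in\mathbb C$ depend on the wave.*

4. ***Positivity.*** *Both constants are positive if $Z_1\ne\emptyset$, and both vanish otherwise. If $Z=\emptyset$, the solution is bounded.*

5. ***Regularity.*** *For almost every $\varphi\in\mathbb T$, the solution $u^\varphi$ is smooth for all time. It satisfies 1–3 with the same constants, and $\|u^\varphi(t)\|_\infty=O(|t|\log^2|t|)$ as $|t|\to\infty$. At its regular points, $u$ is the limit of these solutions as $\varphi\to0$, and it agrees with the classical solution as long as that exists. The data in $\mathcal G$ whose classical solution is global form a residual set.*

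*Proof.* Let $\mathcal G$ consist of the simple potentials with rationally independent frequencies. It is generic by Lemmas 2 and 7. Statements 1–3 are Lemma 11. Statement 4 follows from Lemma 9 and the compactness of $\mathbb T$.

For 5, suppose that $\Delta(\varphi^{z,t})\le\delta$ at some point of $T^2\times[j,j+1]$. Then $\Delta\le C\delta$ on a ball of radius $\delta$ in space-time. By Lemma 10 and Fubini's theorem, this event has probability at most $C\delta$. Letting $\delta\to0$ gives global smoothness almost surely. Taking $\delta=1/(|j|\log^2|j|)$ and applying the Borel–Cantelli lemma gives the growth bound.

As $\varphi\to0$, we have $u^\varphi(\cdot,0)\to u_0$ in $C^\infty$, and $u^\varphi\to u$ at regular points. Continuous dependence identifies $u$ with the classical solution on its interval of existence. It also follows that data with global classical solutions are dense. They form a $G_\delta$ set by local well-posedness. ∎

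**Theorem 2.** *Suppose that the background $u=1$ has two nondegenerate unstable modes satisfying (20). Then $\kappa>0$ and $\nu>0$ for every $u_0\in\mathcal G$ sufficiently close to $1$ in $X_s$. Thus a generic perturbation, however small, produces waves higher than any given $A$ with positive frequency, and*
$$\lim_{T\to\infty}\frac1T\int_0^T\langle|u|^4\rangle\,dt=\infty .$$

*Proof.* Positivity follows from Lemma 12 and Theorem 1(4). The last assertion follows from Theorem 1(1) and Fatou's lemma, applied to $\int_0^\infty4A^3F(A,T)\,dA$. ∎

**Remark.** The probability one statement concerns the solution continued by (9). We have proved global smoothness for residual data and for almost all phases, but not for almost all Fourier coefficients. We have not excluded borderline curves with $Z\ne\emptyset$ and $Z_1=\emptyset$; for them $\kappa=\nu=0$. The asymptotics of $\kappa,\nu$ as $u_0\to1$, and the law of the waiting times between very high waves, remain open.
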